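\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[a4paper,total={450pt,675pt}]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\X}{\mathbb{X}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Smoothing and dispersive properties on universal covers]{Global smoothing and dispersive properties\\ on universal covers of negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\X$ be the universal cover of a closed manifold of negative sectional curvature. We prove that, above a fixed frequency, the Schr\"odinger equation on $\X$ satisfies global-in-time Kato smoothing, dispersive and Strichartz estimates without loss, as it does on hyperbolic space. The curvature may vary, no pinching is assumed, and any smooth periodic potential may be added. We achieve this by continuing the Green function across the high-energy spectrum to a strip of fixed width and describing it at all distances. The proof solves a Riccati equation for its logarithm, using the exponential mixing of the geodesic flow. It also yields an analogue of the Helgason--Fourier transform, with a Plancherel formula.
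\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The long-time behavior of a dispersive wave depends on the shape of the space at infinity. It is usually measured by \emph{smoothing estimates}, which bound weighted $L^2$ norms in space-time, and by \emph{Strichartz estimates}, which bound mixed Lebesgue norms. Negative curvature makes geodesics diverge, so one expects it to favor both.

On non-compact symmetric spaces this expectation has been confirmed. Strichartz estimates hold there in a larger range than in Euclidean space \cite{AnPi09,IoSt09,AMPVZ23}, and global smoothing estimates were obtained by Kaizuka \cite{Kai14} and by Kumar, Ruzhansky and Zhang \cite{KRZ23}. These works rest on the explicit Fourier analysis of the space. Global estimates are also known on many manifolds whose metric converges to a hyperbolic model at infinity, see for instance \cite{BGH10,Che18,DaWa26}.

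The most classical examples of variable negative curvature, the universal covers of closed manifolds, fall outside both theories. Their curvature keeps oscillating all the way to infinity, and there is no model operator to compare with. The purpose of this paper is to show that, at high frequency, the global estimates hold on every such cover.

Throughout, $\X$ is the universal cover of a smooth closed connected manifold $\Gamma\backslash\X$ of dimension $n\ge2$ and negative sectional curvature. We rescale the metric so that the curvature is at most $-1$. We fix an origin $o$ and write $|x|=d(x,o)$, $\langle x\rangle=(1+|x|^2)^{1/2}$ and $B_\rho=\{|x|<\rho\}$. Let
\[
P=-\Delta+V,\qquad D=\sqrt P,\qquad R(\lambda)=(P-\lambda^2)^{-1}\quad(\im\lambda>0),
\]
where $V\ge0$ is smooth and $\Gamma$-invariant. The sign of $V$ is only a normalization, and the main case is $V=0$. Constants implied by $\lesssim$, $\asymp$ and $O(\cdot)$ never depend on the points of $\X$ or on the frequency, unless we say so.

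\subsection{Earlier work on universal covers}
Since B\'erard \cite{Ber77}, the Hadamard parametrix on $\X$ has been used to follow waves of frequency $\lambda$ for a time depending on $\lambda$; see \cite{HSTZ25} for recent Strichartz and spectral projection estimates in nonpositive curvature. A parametrix of finite order does not reach infinite times. There is a real obstruction: Jitomirskaya and Liu \cite{JiLi19} constructed manifolds whose radial curvature tends to $-1$ and whose eigenvalues are dense in the essential spectrum. A single eigenfunction violates every estimate that is global in time.

Convexity methods give absolutely continuous spectrum under additional hypotheses, for instance when the horospheres have constant mean curvature \cite{Xav88,BMP23}. A Fourier transform is available on harmonic manifolds of purely exponential volume growth \cite{BKP21}. On a general cover, the Green function is well understood below the spectrum \cite{AnSc85,Anc87} and at its bottom \cite{LeLi21}, where it is positive. Inside the spectrum, the closest analogue is the theory of trees of finite cone type \cite{KLW13}, where it obeys an exact recursion. To our knowledge, no global smoothing or Strichartz estimate was known on a general negatively curved cover, in any range of frequencies.

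\subsection{Statement of main results}
There is a number $\lambda_0$, depending on $\X$ and $V$, for which the following four theorems hold. We set $\Pi=\one_{(\lambda_0,\infty)}(D)$.

\begin{theorem}[Kato-type smoothing property]\label{thm smoothing}
Let $m>0$ and let $A(x,D)$ be as in Table \ref{table}. Then
\[
\|A(x,D)\,e^{itD^m}\Pi u_0\|_{L^2(\R_t\times\X)}\lesssim\|u_0\|_{L^2(\X)} .
\]
\end{theorem}

\begin{table}[ht]
\renewcommand{\arraystretch}{1.6}
\begin{tabular}{|c|c|c|}
\hline
Type & $A(x,D)$ & Regularity condition\\ \hline
(I) & $|x|^{\alpha-\frac m2}D^{\alpha}$ & $\frac{m-n}2<\alpha<\frac{m-1}2$\\ \hline
(II) & $\langle x\rangle^{-s}D^{\frac{m-1}2}$ & $s>\frac12$\\ \hline
\end{tabular}
\vspace{8pt}
\caption{Smoothing operators for the equation of order $m$.}\label{table}
\end{table}

These are Types (I) and (II) of \cite{KRZ23}, and the conditions are those of $\R^n$. The orders $m=2$ and $m=1$ correspond to the Schr\"odinger and wave equations.

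\begin{theorem}[Dispersive and Strichartz estimates]\label{thm dispersive}
Let $\psi\in C^\infty(\R)$ be supported in $(\lambda_0,\infty)$ and equal to $1$ near $+\infty$. For every $k\ge0$,
\begin{equation}\label{dispersive}
\|e^{itP}\psi(D)\|_{L^1(\X)\to L^\infty(\X)}\lesssim|t|^{-n/2}(1+|t|)^{-k}\qquad\forall\,t\ne0 .
\end{equation}
If $2\le p<\infty$, $2<q<\infty$ and $\frac2p+\frac nq\ge\frac n2$, then
\[
\|e^{itP}\psi(D)u_0\|_{L^p(\R;L^q(\X))}\lesssim\|u_0\|_{L^2(\X)} .
\]
\end{theorem}

This is the enlarged range found on hyperbolic space by Anker and Pierfelice \cite{AnPi09}, including the endpoint. Both theorems come from the following description of the resolvent. Let $J(x,y)$ be the volume density in polar coordinates about $y$, so that $dx=J\,dr\,d\omega$, and put
\[
c_\lambda=\tfrac12(2\pi)^{-\frac{n-1}2}e^{-i\pi\frac{n-3}4}\lambda^{\frac{n-3}2}.
\]

\begin{theorem}[Resolvent estimate]\label{thm resolvent}
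\textup{(i)} There is $\delta>0$ such that the kernel of $R(\lambda)$ continues holomorphically to $\{\re\lambda>\lambda_0,\ |\im\lambda|<\delta\}$. In this region, uniformly for $r=d(x,y)\ge1$,
\begin{equation}\label{green}
R(\lambda;x,y)=c_\lambda\,J(x,y)^{-1/2}e^{i\lambda r+\vartheta},\qquad
\vartheta=\sum_{j=1}^{k-1}\lambda^{-j}\phi_j(x,y)+O(r|\lambda|^{-k})
\end{equation}
for every $k\ge1$. Here $\vartheta$ is holomorphic in $\lambda$ and $\phi_j=O(r)$.

\textup{(ii)} For real $\lambda>\lambda_0$ and all $\rho\ge1/\lambda$,
\[
\|\one_{B_\rho}R(\lambda)\one_{B_\rho}\|_{L^2\to L^2}\lesssim\rho/\lambda .
\]
\end{theorem}

In particular the Green function does not vanish for $r\ge1$. We can therefore form Martin kernels at energies inside the spectrum. They play the role of Helgason's plane waves.

\begin{theorem}[Plancherel formula]\label{thm plancherel}
For $\lambda>\lambda_0$ and $\xi$ in the visual boundary $\partial\X$, the limit
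\[
\mathbf e_\lambda(x,\xi)=\lim_{z\to\xi}\frac{R(\lambda;z,x)}{R(\lambda;z,o)}
\]
exists and is a nowhere vanishing solution of $(P-\lambda^2)\mathbf e=0$. There are finite positive measures $\nu_\lambda$ on $\partial\X$ such that, for all $f\in C_c(\X)$,
\[
\|\Pi f\|_{L^2(\X)}^2=\int_{\lambda_0}^\infty d\lambda\int_{\partial\X}d\nu_\lambda(\xi)\,
\Big|\int_\X f(x)\,\overline{\mathbf e_\lambda(x,\xi)}\,dx\Big|^2 .
\]
\end{theorem}

\begin{remark}
We prove nothing about the bounded range of frequencies below $\lambda_0$, which \cite{KRZ23} also covers on symmetric spaces. The method needs strictly negative curvature, so it does not apply in higher rank.
\end{remark}

Let us explain the proof of Theorem \ref{thm resolvent}. The error of a geometric optics approximation $e^\Phi$ to the Green function is small in $\lambda$, but it decays no faster than $e^\Phi$ at infinity. A Neumann series therefore cannot remove it on the real axis. As in Rytov's method in wave propagation, we look instead for an exact solution $e^{\Phi+f}$. The correction $f$ may grow linearly, provided that its gradient stays small.

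When the equation for $f$ is linearized, only one contribution fails to converge absolutely. It comes from waves that leave the segment $[x,y]$, travel a distance $r$, and are reflected straight back. Their amplitude is essentially $J^{-1}e^{2i\lambda r}$, which has the same total mass on every sphere. In a one-dimensional crystal such waves can add up and open spectral gaps. On $\X$ they cancel, because large spheres equidistribute in the compact quotient. We prove this by showing that a transfer operator with step length $\asymp\log\lambda$ is a contraction. The logarithmic time scale and the frequency-dependent norm are ideas of Dolgopyat \cite{Dol98}, and the dynamical input is Liverani's mixing theorem \cite{Liv04}. Mixing was used for the Green function at the bottom of the spectrum in \cite{LeLi21}.

\subsection{Layout}
Section \ref{sec prelim} collects the geometric and dynamical tools. In Section \ref{sec resolvent} we construct the Green function. Section \ref{sec smoothing} derives the remaining statements from it. The Appendix contains the proofs of two lemmas stated in Section \ref{sec prelim}.

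\section{Preliminaries}\label{sec prelim}

\subsection{Negatively curved manifolds}
For a function of two points we write $r$ for their distance, and $\partial_r$ for the radial derivative in the first point. Such a function is \emph{invariant} if it is unchanged by the diagonal action of $\Gamma$. We fix a smooth $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. We also fix a smooth invariant kernel $\kappa\ge0$, supported in $\{r\le\frac12\}$, with $\int\kappa(p,q)\,dp=1$.

The density $J$ is symmetric, and
\begin{equation}\label{J}
\partial_r\log J=\Delta_xr,\qquad J\ge(\sinh r)^{n-1},\qquad \int_{\rho\le r\le\rho+1}J^{-1}dx=|\mathbb S^{n-1}| .
\end{equation}
On $(\nabla r)^\perp$, the Hessian of $r$ is at least $1$, and it is bounded for $r\ge\frac14$. Thus a normal Jacobi field vanishing at time $0$ satisfies
\begin{equation}\label{jacobi}
|Y(s)|\le e^{s-t}|Y(t)|,\qquad 0<s\le t .
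\end{equation}

We use three standard consequences of Gromov hyperbolicity, see \cite[Ch.~III.H]{BrHa99}. Let $(y|z)_x=\frac12(d(x,y)+d(x,z)-d(y,z))$. First, $d(x,[y,z])\ge(y|z)_x$. Second, the point of $[x,y]$ at distance $(y|z)_x$ from $x$ lies within bounded distance of $[x,z]$ and of $[y,z]$. Third, if $q_0$ is the point of a segment nearest to $x$, then $d(x,q)\ge d(x,q_0)+d(q_0,q)-C$ for all $q$ on the segment. The last fact gives, for fixed $\epsilon>0$,
\begin{equation}\label{chain}
\int_{[y,y']}e^{-\epsilon d(x,q)}\,dq\lesssim e^{-\epsilon d(x,[y,y'])}.
\end{equation}

A smooth invariant function $\phi$ on $\X\times\X$ is called \emph{admissible of size $A$} if
\[
|\phi(x,x)|+|\nabla_x\phi|+|\nabla_y\phi|+e^{r/2}|\nabla_x\nabla_y\phi|\lesssim A .
\]
This notion is symmetric in the two variables. It implies
\begin{align}
|\nabla_x\phi(x,y)-\nabla_x\phi(x,y')|&\lesssim A\,e^{-d(x,[y,y'])/2},\label{T1}\\
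|\phi(x,y)-\phi(x,p)-\phi(p,y)|&\lesssim A\qquad\text{if }d(p,[x,y])\lesssim1 .\label{T2}
\end{align}
Indeed, \eqref{T1} follows from \eqref{chain}. For \eqref{T2}, move $p$ onto $[x,y]$ and integrate the mixed derivative over $[p,x]\times[p,y]$.

Let $\cK$ be the Banach algebra of continuous invariant functions $g(x,y)$ with continuous gradient in $y$ and finite norm
\[
\|g\|_\cK=\|g\|_\infty+[g],\qquad [g]=\sup e^{r/4}|\nabla_yg| .
\]
We use the same notation when $g(x,y)$ takes values in $T_x\X\otimes\mathbb C$. By \eqref{chain},
\begin{equation}\label{T3}
|g(x,y)-g(x,y')|\lesssim[g]\,e^{-d(x,[y,y'])/4}.
\end{equation}

\subsection{The Hadamard parametrix and its logarithm}
Let $\re\lambda\ge1$ and $|\im\lambda|\le1$. Let
\[
F_0=\tfrac i4\big(\tfrac\lambda{2\pi r}\big)^{\frac n2-1}H^{(1)}_{\frac n2-1}(\lambda r)
\]
be the outgoing Euclidean Green function, and put $F_\nu=(\frac1{2\lambda}\partial_\lambda)^\nu F_0$. Since $\X$ has no cut locus, Hadamard's construction \cite[\S17.4]{Hor85} gives real smooth invariant functions $u_\nu$ on $\X\times\X$, with $u_0=(r^{n-1}/J)^{1/2}$, such that $H_N=\sum_{\nu=0}^Nu_\nu F_\nu$ satisfies
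\[
(P_x-\lambda^2)H_N=\delta_y+(P_xu_N)F_N .
\]
For $N>n$ and $r\le2$, the usual bounds on Hankel functions give
\begin{equation}\label{hadamard}
|F_N|\lesssim|\lambda|^{n-N},\qquad |H_N|+|\nabla_xH_N|\lesssim|\lambda|^nr^{1-n}.
\end{equation}

Off the diagonal, the large-argument expansions of the Hankel functions turn $\sum u_\nu F_\nu$ into a formal solution $c_\lambda e^{i\lambda r}\sum_{j\ge0}a_j\lambda^{-j}$, with $a_0=J^{-1/2}$. We define smooth invariant functions $\phi_j$ on $\{r>0\}$ by the formal identity $\sum a_j\lambda^{-j}=\exp\sum\phi_j\lambda^{-j}$. Then
\begin{equation}\label{match}
H_N-c_\lambda\exp\Big(i\lambda r+\sum_{j=0}^N\lambda^{-j}\phi_j\Big)=O(|\lambda|^{n-N})\qquad\text{in }C^1(\{1\le r\le2\}).
\end{equation}
With a dot denoting the complex bilinear product, we have
\begin{equation}\label{riccati}
e^{-\Phi}(P-\lambda^2)e^\Phi=-\Delta\Phi-\nabla\Phi\cdot\nabla\Phi+V-\lambda^2
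\end{equation}
for any function $\Phi$. Comparing powers of $\lambda$, and taking all derivatives in $x$, we get
\begin{equation}\label{transport}
\partial_r\phi_0=-\tfrac12\Delta r,\qquad
2i\,\partial_r\phi_{j+1}=-\Delta\phi_j-\sum_{k+l=j}\nabla\phi_k\cdot\nabla\phi_l+\one_{\{j=0\}}V .
\end{equation}
The advantage of the logarithm is that its derivatives do not grow with $r$.

\begin{lemma}\label{lem wkb}
On $\{r\ge\frac14\}$, each of the functions $\phi=r,\phi_0,\phi_1,\dots$ satisfies, for every $k\ge1$,
\[
|\nabla_y\phi|\lesssim1,\qquad|\nabla_x^k\phi|\lesssim1,\qquad|\nabla_x^k\nabla_y\phi|\lesssim e^{-r/2}.
\]
In particular $\chi(4r)\phi$ is admissible of size $1$.
\end{lemma}

\subsection{Equidistribution of spheres}
Let $\varphi_t$ be the geodesic flow and $\mu$ the Liouville probability measure on the unit tangent bundle of $\Gamma\backslash\X$. By Liverani's theorem \cite{Liv04}, due to Dolgopyat \cite{Dol98} for surfaces, there is $\sigma_0\in(0,1]$ such that
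\begin{equation}\label{mixing}
\Big|\int F_1\,(F_2\circ\varphi_t)\,d\mu-\int F_1\,d\mu\int F_2\,d\mu\Big|\lesssim e^{-\sigma_0t}\|F_1\|_{\rm Lip}\|F_2\|_{\rm Lip}
\end{equation}
for all $t\ge0$ and all Lipschitz functions $F_1,F_2$. We use it in the following form, where $\nabla_1$ is the gradient in the first variable.

\begin{lemma}\label{lem equi}
There is $\sigma\in(0,\frac14]$ with the following property. Let $p\in\X$ and $L\ge10$. Let $a\in C^1(\X\times\R)$ vanish for $|s|\ge1$ and satisfy
\[
|a(z,s)|+|\partial_sa(z,s)|\le1,\qquad|\nabla_za(z,s)|\le e^{-d(z,p)/2}.
\]
If $g\in\cK$ and $\nabla_1g$ is bounded, then there is a number $g_L$, with $|g_L|\le\|g\|_\infty$, such that
\[
\Big|\int_\X a\big(z,d(z,p)-L\big)\big(g(z,p)-g_L\big)\frac{dz}{J(z,p)}\Big|\lesssim e^{-\sigma L}\big(\|g\|_\cK+\|\nabla_1g\|_\infty\big).
\]
\end{lemma}

\section{The Green function at high frequency}\label{sec resolvent}

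Set $\delta=\sigma/32$, fix a large integer $N>n$, and let
\[
\cS=\{\re\lambda>\lambda_N,\ |\im\lambda|<\delta\},\qquad\cS^+=\cS\cap\{\im\lambda>\delta/2\}.
\]
We increase $\lambda_N$ whenever necessary. Implied constants may depend on $N$. The width $\delta$ and the exponents $C_0,C_1,\dots$ below do not.

Define
\[
\Phi=\chi(4r)\Big(i\lambda r+\sum_{j=0}^N\lambda^{-j}\phi_j\Big),\qquad h=\chi(2r)\,e^{-\Phi}(P_x-\lambda^2)e^\Phi .
\]
By Lemma \ref{lem wkb}, $\Phi$ is admissible of size $|\lambda|$ and $\re\Phi$ is admissible of size $1$. By \eqref{riccati}, \eqref{transport} and the same lemma,
\begin{equation}\label{h}
|h|+e^{r/2}|\nabla_yh|\lesssim|\lambda|^{-N}.
\end{equation}
The amplitude of a wave that goes from $y$ to $z$ and back is
\[
w(z,y)=e^{\Phi(z,y)+\Phi(y,z)} .
\]
For $r\ge\frac12$ it equals $J^{-1}e^{2i\lambda r+\Psi}$, where $\Psi$ is admissible of size $|\lambda|^{-1}$. Hence
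\begin{equation}\label{w}
|w|\lesssim J^{-1}e^{r/8}\quad\text{for }\lambda\in\cS,\qquad|w|\lesssim J^{-1}e^{-\delta r/2}\quad\text{for }\lambda\in\cS^+ .
\end{equation}

\subsection{Cancellation of reflected waves}
For a Lipschitz function $u$ on $\X$, put
\[
\|u\|_y=\|u\|_\infty+\big\|e^{d(\cdot,y)/2}\nabla u\big\|_\infty .
\]

\begin{proposition}\label{prop cancel}
Let $y\in\X$, $\|u\|_y<\infty$ and $g\in\cK$. The integral
\[
I_\lambda(u,g)=\int_\X w(z,y)\,u(z)\,g(z,y)\,dz
\]
continues holomorphically from $\cS^+$ to $\cS$, and $|I_\lambda(u,g)|\lesssim|\lambda|^{C_0}\|u\|_y\|g\|_\cK$ on $\cS$.
\end{proposition}

By uniqueness of continuation, it suffices to work in a window $\Lambda<\re\lambda<2\Lambda$ with $\Lambda\ge\lambda_N$. Let $L=4\sigma^{-1}\log\Lambda$, so that
\[
e^{2\delta L}=\Lambda^{1/4},\qquad e^{-L/4}\le e^{-\sigma L}=\Lambda^{-4}.
\]
For $d(z,y)>L$, let $z^*$ be the point of $[y,z]$ at distance $L$ from $z$. We define the transfer operator
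\begin{equation}\label{M}
\cM g(p,y)=\chi(d(p,y))\int_{d(z,y)>L}\kappa(p,z^*)\,\frac{w(z,y)}{w(p,y)}\,g(z,y)\,dz
\end{equation}
and the norm $\|g\|_*=\|g\|_\infty+\Lambda^{-2}(\|\nabla_1g\|_\infty+[g])$. The operator $\cM$ preserves invariance.

\begin{lemma}\label{lem contraction}
We have $\|\cM g\|_*\lesssim\Lambda^{1/4}\|g\|_\cK$ and $\|\cM g\|_*\le\frac12\|g\|_*$.
\end{lemma}

\begin{proof}
We may assume $d(p,y)\ge1$. If $p$ is within distance $\frac12$ of $[y,z]$, then the Gromov products give
\begin{equation}\label{aligned}
d(y,[p,z])\ge d(p,y)-1,\qquad d(z,[p,y])\ge d(z,p)-1 .
\end{equation}
If moreover $d(z,p)\ge2$, then $J(z,y)\asymp J(z,p)J(p,y)$ by \eqref{T2}.

\smallskip\noindent\textbf{Step 1: bounds without cancellation.}
On the support of the integrand in \eqref{M}, both $d(z,p)$ and $d(z,y)-d(p,y)$ differ from $L$ by at most $\frac12$, and
\begin{equation}\label{twist}
\Psi(z,y)-\Psi(p,y)=O(L/\Lambda).
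\end{equation}
Therefore $|w(z,y)/w(p,y)|\lesssim\Lambda^{1/4}J(z,p)^{-1}$. By \eqref{J}, the integral of this quantity over the support is $O(\Lambda^{1/4})$.

A derivative in $p$ costs a factor $O(\Lambda)$. For a derivative in $y$, we use \eqref{jacobi}, \eqref{T1} and \eqref{aligned}:
\[
|\nabla_yz^*|\lesssim e^{-d(p,y)},\quad
\Big|\nabla_y\log\frac{w(z,y)}{w(p,y)}\Big|\lesssim\Lambda e^{-d(p,y)/2},\quad
|\nabla_yg(z,y)|\lesssim[g]e^{-L/4}e^{-d(p,y)/4}.
\]
The derivative of $\chi(d(p,y))$ is supported where $d(p,y)\le2$. Hence
\begin{equation}\label{LY}
\|\cM g\|_\infty\lesssim\Lambda^{1/4}\|g\|_\infty,\qquad
\|\nabla_1\cM g\|_\infty+[\cM g]\lesssim\Lambda^{5/4}\|g\|_\infty+\Lambda^{-3}[g].
\end{equation}
This proves the first assertion.

\smallskip\noindent\textbf{Step 2: gain in the supremum norm.}
In \eqref{M}, replace $e^{\Psi(z,y)-\Psi(p,y)}$ by $1$ and $g(z,y)$ by $g(z,p)$. By \eqref{twist}, \eqref{T3} and \eqref{aligned}, the error is $O(\Lambda^{-3/4}L\|g\|_\infty+\Lambda^{-3}[g])$. We are left with
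\[
Z(g)=\int\kappa(p,z^*)\,e^{2i\lambda(d(z,y)-d(p,y))}\frac{J(p,y)}{J(z,y)}\,g(z,p)\,dz .
\]
In polar coordinates about $y$ we have $J(z,y)^{-1}dz=dr\,d\omega$, and $z^*$ moves at unit speed with $r$. One integration by parts in $r$ gives $Z(1)=O(\Lambda^{-3/4})$.

To apply Lemma \ref{lem equi}, let $\ell(z)=d(z,y)-d(z,p)-d(p,y)$. For $|s|<1$, let $q(z,s)$ be the point of $[y,z]$ at distance $d(z,p)-s$ from $z$. Its distance from $y$ is $d(p,y)+\ell(z)+s$. Put
\[
a(z,s)=\chi\big(\tfrac12d(z,p)\big)\,\kappa(p,q(z,s))\,e^{2i\lambda(\ell(z)+s)}\,\frac{J(p,y)J(z,p)}{J(z,y)},
\]
with $a=0$ if $|s|\ge1$ or if $q(z,s)$ does not exist. On the support of $a$ we have $|s|\le\frac12$ and $d(q,y)\ge\frac12$, so $a$ is smooth.

On this support $p$ is within distance $\frac12$ of $[y,z]$. Thus $\ell$ and the quotient of densities are bounded. By \eqref{T1} and \eqref{aligned}, the $z$-gradients of $\ell$ and of $\log(J(z,p)/J(z,y))$ are $O(e^{-d(z,p)/2})$. The same bound holds for $\nabla_zq$, since its radial part is $\nabla\ell$ and its angular part is controlled by \eqref{jacobi}. So $a/(C\Lambda)$ satisfies the hypotheses of Lemma \ref{lem equi}. As
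\[
Z(g)=e^{2i\lambda L}\int a\big(z,d(z,p)-L\big)\,g(z,p)\,\frac{dz}{J(z,p)},
\]
we obtain
\[
|Z(g)-g_LZ(1)|\lesssim\Lambda^{5/4}e^{-\sigma L}\cdot\Lambda^2\|g\|_*=\Lambda^{-3/4}\|g\|_* .
\]
Together with \eqref{LY}, this shows that $\|\cM g\|_*\lesssim\Lambda^{-3/4}L\,\|g\|_*$. The second assertion follows for large $\lambda_N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop cancel}]
Let $\tilde u(z)=\int\kappa(p,z^*)\chi(d(p,y))u(p)\,dp$ for $d(z,y)>L$, and $\tilde u(z)=0$ otherwise. For $\lambda\in\cS^+$, Fubini's theorem gives
\[
I_\lambda(u,g)-I_\lambda(u,\cM g)=\int w(z,y)\,(u-\tilde u)(z)\,g(z,y)\,dz=:\mathcal B_\lambda(u,g).
\]
We have $|u-\tilde u|(z)\lesssim\|u\|_ye^{-(d(z,y)-L)/2}$. This is trivial if $d(z,y)\le L+3$. Otherwise it follows by integrating $\nabla u$ from $p$ to $z^*$ and then to $z$. By \eqref{w}, $\mathcal B_\lambda$ converges absolutely in the whole window, and $|\mathcal B_\lambda(u,g)|\lesssim e^{L/2}\|u\|_y\|g\|_\infty$.

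Lemma \ref{lem contraction} gives $\|\cM^kg\|_\infty\lesssim2^{-k}\Lambda^{1/4}\|g\|_\cK$. On $\cS^+$ we therefore have $I_\lambda(u,\cM^kg)\to0$, and
\[
I_\lambda(u,g)=\sum_{k\ge0}\mathcal B_\lambda(u,\cM^kg).
\]
The terms are holomorphic and the series converges uniformly in the whole window. It satisfies the required bound with $C_0=\frac2\sigma+\frac14$.
\end{proof}

\subsection{The linearized equation}
Let $b(x,y)$ be smooth, invariant and holomorphic in $\lambda$, with values in $\mathbb C$ or in $T_x\X\otimes\mathbb C$. Suppose that $|b|+e^{r/2}|\nabla_yb|\lesssim|\lambda|^\beta$ for some real $\beta$. For $\lambda\in\cS^+$, define
\[
S_bg(x,y)=\int_\X\chi(d(x,z))\,e^{\Phi(x,z)+\Phi(z,y)-\Phi(x,y)}\,\big(b(x,z)-b(x,y)\big)\,g(z,y)\,dz .
\]
For $(x,y)$ in a compact set, the exponential is bounded by a multiple of $|w(z,o)|$. So the integral converges absolutely and can be differentiated in $y$.

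\begin{proposition}\label{prop S}
The operator $S_b$ continues to a holomorphic family of bounded operators on $\cK$ for $\lambda\in\cS$, and $\|S_b\|\lesssim|\lambda|^{C_0+2+\beta}$.
\end{proposition}

\begin{proof}
Dividing $b$ by $\lambda^\beta$, we may assume $\beta=0$. Fix $x,y$ and let $r=d(x,y)$. Choose $\eta\in C_c^\infty(-1,1)$ with $\sum_j\eta(\cdot-j)=1$. For integers $0\le j\le r+1$, put $\eta_j(z)=\eta((y|z)_x-j)$, and let $p_j$ be the point of $[x,y]$ at distance $\min(j,r)$ from $x$.

For $z$ in the support of $\eta_j$, the point $p_j$ is within bounded distance of the three sides of the triangle $xyz$. Writing $t=d(z,p_j)$, we have, up to additive constants,
\begin{equation}\label{tripod}
\begin{gathered}
d(x,z)\ge j+t,\qquad d(y,z)\ge r-j+t,\\
d(x,[y,z])\ge j,\qquad d(y,[x,z])\ge r-j,\qquad d(z,[x,y])\ge t .
\end{gathered}
\end{equation}
Define $U_j$ by
\[
\eta_j(z)\,\chi(d(x,z))\,e^{\Phi(x,z)+\Phi(z,y)-\Phi(x,y)}=w(z,p_j)\,U_j(z).
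\]
Applying \eqref{T2} to $\re\Phi$ on the three sides, we get $|U_j|\lesssim1$. By \eqref{T1} and \eqref{tripod}, the $z$-gradients of
\[
(y|z)_x,\qquad\Phi(x,z)-\Phi(p_j,z),\qquad\Phi(z,y)-\Phi(z,p_j)
\]
are $O(|\lambda|e^{-t/2})$. The gradient of $\chi(d(x,z))$ is supported where $t\lesssim1$. Hence $\|U_j\|_{p_j}\lesssim|\lambda|$.

Let $v(z)$ be holomorphic in $\lambda$ and satisfy $|v|+e^{t/2}|\nabla v|\le A$ on the support of $\eta_j$. We claim that the following integral continues to $\cS$, with
\begin{equation}\label{piece}
\Big|\int w(z,p_j)\,U_j(z)\,v(z)\,g(z,y)\,dz\Big|\lesssim A\,|\lambda|^{C_0+1}\|g\|_\cK .
\end{equation}
With $g(z,p_j)$ in place of $g(z,y)$, this is Proposition \ref{prop cancel}. The difference $g(z,y)-g(z,p_j)$ is $O([g]e^{-t/4})$ by \eqref{T3}, so its contribution converges absolutely on $\cS$ by \eqref{w}. This proves the claim.

Take $v=b(x,z)-b(x,y)$. By \eqref{chain} and \eqref{tripod} we have $A\lesssim e^{-j/2}$. Summing over $j$ gives $|S_bg(x,y)|\lesssim|\lambda|^{C_0+1}\|g\|_\cK$.

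Next, differentiate $S_bg$ in $y$, and only then insert the partition $\eta_j$. There are three terms.
\begin{itemize}
\item The first is of the form \eqref{piece} with
\[
v=\big(\nabla_y\Phi(z,y)-\nabla_y\Phi(x,y)\big)\big(b(x,z)-b(x,y)\big).
\]
By \eqref{T1} and \eqref{tripod}, $A\lesssim|\lambda|e^{-(r-j)/2}e^{-j/2}=|\lambda|e^{-r/2}$.
\item The second is of the form \eqref{piece} with $v=-\nabla_yb(x,y)$, and $A\lesssim e^{-r/2}$.
\item In the third the derivative falls on $g$. The integrand is bounded by a multiple of $|w(z,p_j)|\,e^{-j/2}\,[g]\,e^{-(r-j+t)/4}$, so the integral converges absolutely on $\cS$.
\end{itemize}
Summing over $j$, we get
\[
|\nabla_yS_bg(x,y)|\lesssim|\lambda|^{C_0+2}\big((1+r)e^{-r/2}+e^{-r/4}\big)\|g\|_\cK\lesssim|\lambda|^{C_0+2}e^{-r/4}\|g\|_\cK .
\]

Thus all the evaluations that define $\|S_bg\|_\cK$ continue to $\cS$ with uniform bounds. By Cauchy's estimates, the Taylor series of $S_b$ converge in operator norm on discs contained in $\cS$. This continues $S_b$ itself, step by step, from $\cS^+$ to $\cS$.
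\end{proof}

We now glue the two approximations of Section \ref{sec prelim}. Put
\[
H^\flat=(1-\chi(r))H_N,\qquad G_0=H^\flat+c_\lambda\,\chi(r)\,e^\Phi .
\]
By \eqref{hadamard} and \eqref{match},
\begin{equation}\label{G0}
(P_x-\lambda^2)G_0=\delta_y+E_0+c_\lambda\,\chi(r)\,e^\Phi h,
\end{equation}
where $E_0=O(|\lambda|^{n-N})$ is supported in $\{r\le2\}$. For a kernel $k(x,z)$, write
\[
\cT_kg(x,y)=\int k(x,z)\,e^{\Phi(z,y)-\Phi(x,y)}g(z,y)\,dz .
\]
Suppose that $k$ is invariant, continuous off the diagonal, supported in $\{r\le2\}$ and bounded by $r^{1-n}$. Then $\cT_k$ has norm $O(|\lambda|)$ on $\cK$. Indeed, for $d(x,z)\le2$ the exponential is bounded and its $y$-gradient is $O(|\lambda|e^{-d(x,y)/2})$.

Let $\lambda\in\cS^+$, $g\in\cK$ and $f=\cT_{G_0}g$; this integral converges absolutely. Differentiating it gives $\nabla_xf=\cT'g$, where
\[
\cT'=c_\lambda S_{\nabla_x\Phi}+\cT_{\nabla_xH^\flat+c_\lambda e^\Phi\nabla_x\chi(r)}-(\nabla_x\Phi)\,\cT_{H^\flat}.
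\]
Now apply $P_x-\lambda^2$ to $e^\Phi f$, use \eqref{G0}, divide by $e^\Phi$ and subtract $hf$. We obtain
\begin{equation}\label{linear}
-\Delta_xf-2\nabla_x\Phi\cdot\nabla_xf=g+\cE g\quad\text{on }\{r>1\},\qquad
\cE=c_\lambda S_h+\cT_{E_0}-h\,\cT_{H^\flat}.
\end{equation}
By Proposition \ref{prop S}, \eqref{hadamard} and \eqref{h}, the operators $\cT'$ and $\cE$ continue holomorphically to $\cS$. Their norms on $\cK$ satisfy
\begin{equation}\label{norms}
\|\cT'\|\le|\lambda|^{C_1},\qquad\|\cE\|\le|\lambda|^{C_1-N}.
\end{equation}

\subsection{The Riccati equation and the resolvent}

\begin{proposition}\label{prop exact}
Let $N\ge2C_1+3$. There is an invariant function $f(x,y)$, of class $C^1$ in $x$ and holomorphic in $\lambda\in\cS$, such that
\[
f(y,y)=0,\qquad\|\nabla_xf\|_\cK\le|\lambda|^{C_1+1-N},\qquad(P_x-\lambda^2)e^{\Phi+f}=0\quad\text{on }\{r>1\}.
\]
\end{proposition}

\begin{proof}
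By \eqref{h} and \eqref{norms}, the map
\[
g\longmapsto-h-\cE g+\cT'g\cdot\cT'g
\]
is a contraction of the ball of radius $|\lambda|^{1-N}$ in $\cK$. Its fixed point $g$ is a locally uniform limit of iterates of $0$, so it is holomorphic in $\lambda$. Let $f(x,y)$ be the line integral of $\cT'g(\cdot,y)$ along $[y,x]$.

For $\lambda\in\cS^+$ we have $f(x,y)=\cT_{G_0}g(x,y)-\cT_{G_0}g(y,y)$. Hence $\nabla_xf=\cT'g$. By \eqref{riccati} and \eqref{linear}, on $\{r>1\}$,
\[
e^{-\Phi-f}(P_x-\lambda^2)e^{\Phi+f}=h+g+\cE g-\cT'g\cdot\cT'g=0 .
\]
The identities $\nabla_xf=\cT'g$ and $(P_x-\lambda^2)e^{\Phi+f}=0$, read in the sense of distributions, extend to $\cS$ by analytic continuation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm resolvent}\,(i)]
Let $\Theta=\Phi+f$. We have $|f|\le|\lambda|^{C_1+1-N}r$. If $d(y,y')\le1$, then integrating $\nabla_xf(\cdot,y)-\nabla_xf(\cdot,y')$ along $[y,x]$ gives $|f(x,y)-f(x,y')|\lesssim1$. Consequently
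\begin{equation}\label{harnack}
|e^{\Theta(x,y')-\Theta(x,y)}|\lesssim e^{Cd(y,y')},\qquad|e^{-\Theta}|\lesssim e^{Cr}.
\end{equation}

Put $G=H^\flat+c_\lambda\chi(r)e^\Theta$. By Proposition \ref{prop exact},
\[
(P_x-\lambda^2)G=\delta_y+E,\qquad E=(1-\chi(r))(P_xu_N)F_N+[P_x,\chi(r)](c_\lambda e^\Theta-H_N).
\]
The error $E$ is supported in $\{r\le2\}$, and $E=O(|\lambda|^{C_2-N})$ by \eqref{hadamard} and \eqref{match}. Take $N>C_2$. The kernel of the operator $E^k$ is supported in $\{r\le2k\}$ and bounded by $(C|\lambda|^{C_2-N})^k$. Fix $M$ large compared with the constant $C$ in \eqref{harnack} and with the rate of volume growth. For large $\lambda_N$, the series $\tilde E=\sum_{k\ge1}(-E)^k$ is holomorphic on $\cS$ and
\begin{equation}\label{Etilde}
|\tilde E(x,y)|\lesssim|\lambda|^{C_2-N}e^{-Mr}.
\end{equation}

Let $\lambda\in\cS^+$. Then $|e^\Theta|^2\lesssim J^{-1}e^{-\delta r/2}$, so $Gu\in L^2(\X)$ for every bounded $u$ with compact support. Since $P$ is essentially self-adjoint, $Gu=R(\lambda)(1+E)u$. Applying this to the partial sums of the Neumann series, we find
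\begin{equation}\label{RG}
R(\lambda)=G+G\tilde E .
\end{equation}
The right-hand side is holomorphic on $\cS$ and provides the continuation. From \eqref{hadamard}, \eqref{match}, \eqref{harnack} and \eqref{Etilde} we obtain
\begin{equation}\label{final}
R(\lambda;x,y)=
\begin{cases}
H_N+O(|\lambda|^{C_3-N})&\text{if }r\le1,\\[3pt]
c_\lambda\,e^{\Theta}\big(1+O(|\lambda|^{C_3-N})\big)&\text{if }r\ge1 .
\end{cases}
\end{equation}

Given $k$, a large enough $N$ now yields \eqref{green} for $\re\lambda>\lambda_N$. The function $\vartheta$ does not depend on $N$, because it is continuous in $(x,y)$ and small at $r=1$. Finally, choose $\lambda_0$ so that \eqref{green} holds with $k=1$. In the bounded region $\lambda_0<\re\lambda\le\lambda_N$, the case of general $k$ follows from the case $k=1$, since $\phi_j=O(r)$ by Lemma \ref{lem wkb}.
\end{proof}

\section{Smoothing and dispersive properties}\label{sec smoothing}

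We enlarge $\lambda_0$ so that part (i) of Theorem \ref{thm resolvent} holds for $\re\lambda>\lambda_0/4$, with $|\vartheta|\le r/8$. By Stone's formula, the spectral measure of $D$ on $(\lambda_0/4,\infty)$ is $Q_\lambda\,d\lambda$, where $Q_\lambda$ is the nonnegative form with kernel
\[
Q_\lambda(x,y)=\tfrac{2\lambda}\pi\im R(\lambda;x,y).
\]

\begin{lemma}\label{lem amplitude}
For every $k_0$ we can write $Q_\lambda(x,y)=\sum_\pm e^{\pm i\lambda r}a_\pm(\lambda;x,y)$ on $\lambda\ge\lambda_0/2$, with
\[
|\partial_\lambda^ka_\pm|\lesssim\lambda^{n-1-k}(1+\lambda r)^{-\frac{n-1}2}e^{-r/4},\qquad0\le k\le k_0 .
\]
\end{lemma}

\begin{proof}
For $r\ge1$, Cauchy's estimates for the remainder in \eqref{green} give $|\partial_\lambda^k\vartheta|\lesssim r\lambda^{-1-k}$. The claim follows, since $J^{-1/2}|e^\vartheta|\lesssim e^{-3r/8}$.

For $r\le1$, use \eqref{final} with $N$ large. The remainder is holomorphic, so its derivatives are also $O(\lambda^{C_3-N})$. (On a bounded range of $\lambda$ this follows from \eqref{final} with a fixed $N$.) The function $\im F_0$ is a multiple of $\lambda^{n-2}\int_{\mathbb S^{n-1}}e^{i\lambda r\omega_1}d\omega$, so $\lambda\im F_0$ has the stated form by stationary phase. For $r\le1$ this form is preserved when $F_0$ is replaced by $F_\nu=(\frac1{2\lambda}\partial_\lambda)^\nu F_0$.
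\end{proof}

\subsection{Resolvent estimate and smoothing property}

\begin{proof}[Proof of Theorem \ref{thm resolvent}\,(ii)]
\textbf{Case (i): $1/\lambda\le\rho\le\log\lambda$.}
Let $\beta\in C_c^\infty(\frac12,2)$ equal $1$ near $1$. The operator $(1-\beta(D/\lambda))(P-\lambda^2)^{-1}$ has norm $O(\lambda^{-2})=O(\rho/\lambda)$. For the other part we use
\[
\beta(D/\lambda)R(\zeta)=\frac i\zeta\int_0^\infty e^{i\zeta t}\cos(tD)\,\beta(D/\lambda)\,dt,\qquad\im\zeta>0,
\]
and let $\zeta\to\lambda$. The times $t\le4\rho$ contribute $O(\rho/\lambda)$. If $t\ge4\rho$ and $x,y\in B_\rho$, then $t\ge2r$. By Lemma \ref{lem amplitude} and integration by parts, the kernel of $\cos(tD)\beta(D/\lambda)$ is then $O(\lambda^n(\lambda t)^{-k})$. Since $|B_\rho|\lesssim\rho^ne^{C\rho}$, these times contribute at most a multiple of
\[
\frac{|B_\rho|}\lambda\int_{4\rho}^\infty\lambda^n(\lambda t)^{-k}dt\lesssim\frac\rho\lambda\,e^{C\rho}(\lambda\rho)^{n-k}\lesssim\frac\rho\lambda,
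\]
provided that $k\ge n+C$.

\smallskip\noindent\textbf{Case (ii): $\rho\ge\log\lambda$.}
We use the maximum principle, in the manner of \cite{TaZw98,Bur04}. By part (i) and \eqref{final}, the operator $W(\zeta)=\lambda\one_{B_\rho}R(\zeta)\one_{B_\rho}$ is holomorphic on $|\zeta-\lambda|\le\delta/2$, with $\|W\|\le e^{C\rho}$. On the line $\im\zeta=\delta/(4\rho)$, self-adjointness gives $\|W\|\lesssim\rho$. Consider the part of the disc below this line. Its circular boundary has harmonic measure $O(1/\rho)$ as seen from $\lambda$. Since $\log\|W\|$ is subharmonic,
\[
\log\|W(\lambda)\|\le\log(C\rho)+O(1/\rho)\cdot C\rho .
\]
Thus $\|W(\lambda)\|\lesssim\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm smoothing}]
By Theorem \ref{thm resolvent}\,(ii) and the bound $|Q_\lambda(x,y)|\lesssim\lambda^{n-1}$,
\[
\|\one_{B_\rho}Q_\lambda\one_{B_\rho}\|\lesssim\min\{\rho,\lambda^{n-1}\rho^n\}\qquad\forall\,\rho>0 .
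\]
The map $u\mapsto\langle Q_\lambda u,u\rangle^{1/2}$ is a seminorm. Summing over dyadic shells, we get
\[
\|\langle x\rangle^{-s}Q_\lambda\langle x\rangle^{-s}\|\lesssim1\quad(s>\tfrac12),\qquad
\||x|^{-s}Q_\lambda|x|^{-s}\|\lesssim\lambda^{2s-1}\quad(\tfrac12<s<\tfrac n2).
\]
For a weight $\omega$, Kato's argument \cite{Kat66}, that is, duality and the Plancherel formula in $t$, gives
\[
\|\omega\,D^\alpha e^{itD^m}\Pi u_0\|_{L^2(\R_t\times\X)}^2\le
2\pi\sup_{\lambda>\lambda_0}\frac{\lambda^{2\alpha}\|\omega Q_\lambda\omega\|}{m\lambda^{m-1}}\,\|u_0\|_{L^2(\X)}^2 .
\]
Type (I) follows with $\omega=|x|^{-s}$ and $s=\frac m2-\alpha$. Type (II) follows with $\omega=\langle x\rangle^{-s}$ and $\alpha=\frac{m-1}2$.
\end{proof}

\subsection{Dispersive and Strichartz estimates}

\begin{proof}[Proof of Theorem \ref{thm dispersive}]
By Lemma \ref{lem amplitude} and a dyadic partition of unity, the kernel of $e^{itP}\psi(D)$ is a sum over dyadic $\Lambda\ge1$ of integrals
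\[
K_\Lambda^\pm=\int e^{i(t\lambda^2\pm r\lambda)}a_\pm(\lambda;x,y)\,\psi(\lambda)\,\beta(\lambda/\Lambda)\,d\lambda,\qquad\beta\in C_c^\infty(\tfrac12,2).
\]
The condition $\frac12|t|\Lambda\le r\le8|t|\Lambda$ holds for boundedly many $\Lambda$. For those, van der Corput's lemma gives
\[
|K_\Lambda^\pm|\lesssim|t|^{-\frac12}\Lambda^{n-1}(\Lambda r)^{-\frac{n-1}2}e^{-r/4}\lesssim|t|^{-\frac n2}e^{-|t|/8}.
\]
For all other $\Lambda$, the derivative of the phase is at least $\frac12|t|\Lambda$ in modulus. Then $|K_\Lambda^\pm|\lesssim\Lambda^n(1+|t|\Lambda^2)^{-k_0}$. Summing, with $k_0$ large, proves \eqref{dispersive}.

We conclude by the $TT^*$ argument, as in \cite{AnPi09}. Put $\theta=\frac n2-\frac nq\in(0,\frac2p]$. Interpolating \eqref{dispersive} for $|\psi|^2$ with the $L^2$ bound, we get
\[
\big\|e^{itP}|\psi|^2(D)\big\|_{L^{q'}\to L^q}\lesssim|t|^{-\theta}(1+|t|)^{-2}.
\]
Convolution with the right-hand side maps $L^{p'}(\R)$ to $L^p(\R)$. This follows from Young's inequality if $\theta<\frac2p$, and from the Hardy--Littlewood--Sobolev inequality if $\theta=\frac2p<1$. The only case left is $p=2$, $q=\frac{2n}{n-2}$, $n\ge3$. It follows from \eqref{dispersive} and the $L^2$ bound by the endpoint theorem of Keel and Tao \cite{KeTa98}.
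\end{proof}

\subsection{Plancherel formula}

\begin{proof}[Proof of Theorem \ref{thm plancherel}]
Fix $\lambda>\lambda_0$ and let $x$ stay in a compact set. In this proof, constants may depend on both. For large $|z|$, put
\[
W(z)=e^{\Theta(z,o)},\qquad v_x(z)=R(\lambda;z,x)/W(z).
\]
By \eqref{harnack} and \eqref{final}, $|v_x|\asymp1$. Since $\nabla_1\Theta\in\cK$, \eqref{T3} and \eqref{harnack} give
\[
\big|\nabla_z\big(G(z,y)/W(z)\big)\big|\lesssim e^{(C+1)|y|}e^{-|z|/4}\qquad\text{if }d(z,y)\ge2 .
\]
Insert this into \eqref{RG}. By \eqref{Etilde}, the integral in $y$ converges, and the region $d(z,y)\le2$ contributes $O(e^{(C-M)|z|})$. Hence $|\nabla v_x(z)|\lesssim e^{-|z|/4}$.

By \eqref{chain}, $v_x$ extends continuously to $\partial\X$, locally uniformly in $x$. So $\mathbf e_\lambda(x,\xi)=v_x(\xi)/v_o(\xi)$ exists and does not vanish. The kernel of $R(\lambda)$ is symmetric, so $\mathbf e_\lambda(\cdot,\xi)$ is a locally uniform limit of solutions of $(P-\lambda^2)u=0$. It is therefore a solution.

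On $\{|z|>1\}$, the current $\im(\overline W\nabla W)$ is divergence free, and its radial component is comparable to $\lambda|W|^2$. The measures $\mu_\rho=\im(\overline W\partial_rW)\,dS$ on the spheres $\partial B_\rho$ are thus positive and have the same total mass. In particular $\int_{\partial B_\rho}|W|^2dS\lesssim1$. Let $\mu_\infty$ be a weak limit point of $\mu_\rho$ as $\rho\to\infty$; it is a measure on $\partial\X$.

For $x\ne x'$, apply Green's formula on $B_\rho$ to $u=R(\lambda;\cdot,x)$ and $u'=R(\lambda;\cdot,x')$:
\[
\im R(\lambda;x,x')=\frac1{2i}\int_{\partial B_\rho}\big(\overline{u'}\,\partial_ru-u\,\partial_r\overline{u'}\big)\,dS
=\int v_x\overline{v_{x'}}\,d\mu_\rho+O(e^{-\rho/4}).
\]
Let $\rho\to\infty$ and set $\nu_\lambda=\frac{2\lambda}\pi|v_o|^2\mu_\infty$. Then
\[
Q_\lambda(x,x')=\int_{\partial\X}\mathbf e_\lambda(x,\xi)\,\overline{\mathbf e_\lambda(x',\xi)}\,d\nu_\lambda(\xi).
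\]
The theorem follows from $\|\Pi f\|^2=\int_{\lambda_0}^\infty\langle Q_\lambda f,f\rangle\,d\lambda$.
\end{proof}

\appendix
\section{Proofs of two lemmas}

\begin{proof}[Proof of Lemma \ref{lem wkb}]
Fix $y$ and work on $\{r\ge\frac14\}$, with derivatives taken in $x$. For $\epsilon\in\{0,\frac12\}$, let $\mathcal C_\epsilon$ be the class of tensors whose covariant derivatives of every order $k\ge0$ are $O(e^{-\epsilon r})$, uniformly in $y$. By cocompactness, $V$ and the curvature tensor belong to $\mathcal C_0$. For the same reason, all functions considered below have uniformly bounded derivatives at $r=\frac14$. Put $\mathbf n=\nabla r$ and $\mathrm A=\nabla\mathbf n$. We claim that
\begin{equation}\label{claim}
\mathbf n\in\mathcal C_0,\qquad\text{and}\qquad\partial_r\phi\in\mathcal C_\epsilon\ \Longrightarrow\ \nabla\phi\in\mathcal C_\epsilon .
\end{equation}

Assume the first assertion for the moment. Let $F=\partial_r\phi$ and $T=\nabla^k\phi$, and argue by induction on $k\ge1$. Permuting the arguments of $T$ produces only curvature terms with derivatives of $\phi$ of orders between $1$ and $k-1$. Differentiating $\mathbf n\cdot\nabla\phi=F$ a total of $k-1$ times therefore shows that every component of $T$ with an argument equal to $\mathbf n$ is $O(e^{-\epsilon r})$. Differentiating $k$ times gives
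\begin{equation}\label{damped}
\nabla_{\mathbf n}T+\sum_{j=1}^kT(\cdot,\dots,\mathrm A\,\cdot,\dots,\cdot)=\nabla^kF+O\Big(\sum_{1\le l<k}|\nabla^l\phi|\Big)=O(e^{-\epsilon r}),
\end{equation}
where $\mathrm A$ acts on the $j$-th argument. The space $\mathbf n^\perp$ is parallel along the rays from $y$, it is preserved by $\mathrm A$, and $\mathrm A\ge1$ on it. So the restriction $T^\perp$ of $T$ to $\mathbf n^\perp$ satisfies
\[
\partial_r|T^\perp|\le-k|T^\perp|+O(e^{-\epsilon r}).
\]
Since $k>\epsilon$, we get $|T^\perp|\lesssim e^{-\epsilon r}$, which completes the induction.

The first assertion in \eqref{claim} is proved in the same way. The tensors $\nabla r$ and $\nabla^2r$ are bounded. For $k\ge3$ and $T=\nabla^kr$, differentiate the identity $\frac12|\nabla r|^2=\frac12$. After $k-1$ derivatives we get a bound on the components of $T$ containing $\mathbf n$. After $k$ derivatives we get \eqref{damped}, with a right-hand side made of curvature terms and of products of $\nabla^lr$ with $l<k$. These are bounded by induction. This proves \eqref{claim}.

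Now let $Y$ be a unit vector at $y$, acting as a derivative in $y$. From $|\nabla r|^2=1$ we get $\partial_r(Yr)=0$, so $\nabla Yr\in\mathcal C_{1/2}$ by \eqref{claim}. As $|Yr|\le1$, the lemma holds for $\phi=r$.

Next, suppose that $\partial_r\phi=F$, with $F\in\mathcal C_0$ and $YF\in\mathcal C_{1/2}$. Then $\nabla\phi\in\mathcal C_0$, and
\[
\partial_r(Y\phi)=YF-\nabla Yr\cdot\nabla\phi\in\mathcal C_{1/2}.
\]
Hence $Y\phi$ is bounded and $\nabla Y\phi\in\mathcal C_{1/2}$, so the lemma holds for $\phi$. By \eqref{transport} and $YV=0$, this applies successively to $\phi_0,\phi_1,\dots$
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem equi}]
The proof is a form of Margulis' thickening argument. Normalize $\|g\|_\cK+\|\nabla_1g\|_\infty=1$. For a unit tangent vector $v$, write $z_t=\exp(tv)$. Choose $b\ge1$ such that $\varphi_t$ has Lipschitz constant $O(e^{b|t|})$, and put $\tau=2+\sigma_0L/(4b)$. Then $\tau\le L-2$.

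The function $\tilde g(v)=g(z_0,z_{-\tau})$ is $\Gamma$-invariant, and its Lipschitz norm is $O(e^{b\tau})$. Let $g_L$ be its Liouville mean. For $\tau'\ge2$, define
\[
F_{t,\tau'}(v)=\kappa(z_0,p)\;a\big(z_{\tau'},\,d(z_{\tau'},p)-\tau'+t-L\big)\,\frac{J(z_{\tau'},z_0)}{J(z_{\tau'},p)} .
\]
This function vanishes unless $d(z_0,p)\le\frac12$ and $|t-L|\le2$. Insert $1=\int\kappa(z_0,p)\,dz_0$ into the integral of the lemma, and use polar coordinates about $z_0$. The integral becomes
\[
\int_{L-2}^{L+2}dt\int_{S\X}F_{t,t}(v)\,\big(g(z_t,p)-g_L\big)\,dv .
\]

By \eqref{T1}, the derivatives in $\tau'$ of $d(z_{\tau'},p)-d(z_{\tau'},z_0)$ and of the logarithm of the quotient of densities are $O(e^{-\tau'/2})$. Together with the hypotheses on $a$, this gives $|\partial_{\tau'}F_{t,\tau'}|\lesssim e^{-\tau'/2}$. Hence $F_{t,t}=F_{t,\tau}+O(e^{-\tau/2})$. Integrating the gradient of $g(z_t,\cdot)$ from $p$ to $z_0$ and then to $z_{t-\tau}$, we also get
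\[
g(z_t,p)=\tilde g(\varphi_tv)+O(e^{-\tau/4}).
\]
Up to an error $O(e^{-\tau/4})$, the inner integral is therefore $\int F_{t,\tau}\,(\tilde g\circ\varphi_t-g_L)\,dv$. The sum of the $\Gamma$-translates of $F_{t,\tau}$ has Lipschitz norm $O(e^{b\tau})$. By \eqref{mixing}, the last integral is $O(e^{2b\tau-\sigma_0t})=O(e^{-\sigma_0L/2})$. The lemma follows with $\sigma=\sigma_0/(16b)$.
\end{proof}

\end{document}
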